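# Dimension-free differentiable rigidity via Cayley hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two closed Riemannian $n$-manifolds that are close enough as metric spaces are diffeomorphic. This was proved by Shikata for the Lipschitz distance, and by Gromov for the Gromov–Hausdorff distance under bounds on the curvature and the injectivity radius. In both theorems the threshold depends on $n$. For the first one, Karcher obtained a threshold of order $n^{-1/2}$.

We prove that both thresholds can be taken to be absolute constants, with no assumption on the fundamental group. In high dimension, a map that nearly preserves distances can be far from every isometry. We show that a family of such maps can nevertheless be deformed, after stabilization, into a family of isometries. This deformation induces an isotopy of submanifolds of codimension two, the Cayley hypersurfaces, and surgery converts the isotopy into a diffeomorphism.

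## 1 Introduction

The *distortion* of a bi-Lipschitz homeomorphism $f$ is the number $\operatorname{Lip}(f)\operatorname{Lip}(f^{-1})$. Riemannian manifolds related by a homeomorphism of finite distortion need not be diffeomorphic, as the exotic seven-spheres show. They are diffeomorphic when the distortion is close to $1$. This fact is used to turn metric estimates into differentiable sphere theorems and finiteness theorems.

Shikata [22] proved in 1966 that distortion $1+\varepsilon(n)$ suffices for closed $n$-manifolds. Karcher improved the constant [11], and his mollifier smoothing [12] gives $\varepsilon(n)=(8(n-1)/\pi)^{-1/2}$. This is the best published bound that we know. Kondo and Tanaka [14] obtain a criterion independent of $n$ for twisted spheres, by also bounding second derivatives. Gromov [7] proved that Gromov–Hausdorff closeness implies Lipschitz closeness under bounds on the curvature and the injectivity radius, and Burago, Malev and Novikov [2] gave a direct proof. Their constants also depend on $n$.

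Smoothing arguments of this kind rest on the given map being nearly linear on small balls, and this fails in high dimension. Matoušková [15] constructed maps of the unit ball with distortion arbitrarily close to $1$ that stay far from every isometry. Kalton [10] showed that the loss is of order $\log n$. It is therefore natural to ask whether distinct smooth structures can come arbitrarily close to one another as the dimension grows.

We show that they cannot. **There is an absolute constant $\varepsilon>0$ such that every homeomorphism of distortion at most $1+\varepsilon$ between closed Riemannian manifolds is homotopic to a diffeomorphism.** Likewise, two closed $n$-manifolds with $|\sec|\le1$ and injectivity radius at least $1$ are diffeomorphic as soon as their Gromov–Hausdorff distance is less than $\varepsilon$.

The proof combines Dold's fixed point transfer [5], the infinite loop spaces of Boardman and Vogt [1], and the Cayley trick of algebraic geometry, which replaces a system of equations by a single equation (see [9, 19]). Here the Cayley trick realizes the periodicity of the surgery groups. A different geometric realization of periodicity is due to Cappell and Weinberger [4].

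## 2 Riemannian geometry

The manifolds $M$ and $N$ are closed, connected and of dimension $n$. **All constants implied by $O(\cdot)$ are absolute**, and $\delta>0$ is always smaller than a suitable absolute constant. We write $I=[0,1]$.

### 2.1 Normal coordinates

We denote by $\log_p$ the inverse of $\exp_p$, and by $P_{pq}$ the parallel transport from $q$ to $p$ along the shortest geodesic. The following estimates are standard consequences of Jacobi field comparison [12, Appendices], [3, Chapter 6]. They use only the bound $|R(u,v)w|=O(\delta)|u||v||w|$, so the dimension does not enter.

**Lemma 2.1.** *Assume that $|\sec|\le\delta$ and that the injectivity radius exceeds $100$. Let $d(p,q)\le10$.*

1. *On the ball of radius $10$ in the tangent space at $q$, the map $\exp_q$ changes distances by $O(\delta)$, and $\log_p\circ\exp_q$ is $O(\delta)$-close in $C^1$ to $a\mapsto\log_pq+P_{pq}a$.*
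2. *The vector fields $q\mapsto\log_qp$ and $q\mapsto P_{qp}a$ have covariant derivatives $-\mathrm{id}+O(\delta)$ and $O(\delta|a|)$ respectively.*
3. *Parallel transport along a curve of length at most $10$ from $q$ to $p$ equals $P_{pq}+O(\delta)$.*

### 2.2 Close manifolds and near-isometries

**Close manifolds.** We say that $M$ and $N$ are *$\delta$-close* if both satisfy the assumptions of Lemma 2.1 and there are smooth maps $f:M\to N$ and $g:N\to M$ such that:

- $g\circ f$ and $f\circ g$ move every point by at most $\delta$;
- $f$ and $g$ change every distance not exceeding $20$ by at most $\delta$.

In particular, $f$ is a homotopy equivalence.

**Near-isometries.** Let $V$ and $V'$ be Euclidean spaces of the same dimension. A continuous map $h:V\to V'$ is a *$\delta$-near-isometry* if $h(\lambda a)=\lambda h(a)$ for all $\lambda\in\mathbb R$ and
$$|\langle h(a),h(b)\rangle-\langle a,b\rangle|\le\delta\,|a|\,|b|\qquad(a,b\in V).$$
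Such a map is odd and vanishes only at $0$, so it is surjective by Borsuk's theorem. By the Cauchy–Schwarz inequality, a direct sum of $\delta$-near-isometries is a $\delta$-near-isometry, with the same $\delta$.

Suppose that $M$ and $N$ are $\delta$-close. For $y\in N$ and $a\in T_{g(y)}M$ with $|a|\le1$, put
$$k_y(a)=\log_yf(\exp_{g(y)}a).$$
This map changes distances by $O(\delta)$ and $|k_y(0)|\le\delta$, so it changes inner products by $O(\delta)$. Hence
$$h_y(a)=\frac{|a|}{2}\Big(k_y\big(a/|a|\big)-k_y\big(-a/|a|\big)\Big)\tag{1}$$
defines a fibrewise $O(\delta)$-near-isometry $h:g^*TM\to TN$. Expanding $|h_y(a)-k_y(a)|^2$ into inner products of values of $k_y$ gives
$$|h_y(a)-k_y(a)|=O(\sqrt\delta)\qquad(|a|\le1).\tag{2}$$

## 3 Cayley hypersurfaces

Let $m\ge3$. We denote by $\mathbb D$ and $\mathbb S$ the unit ball and the unit sphere of $\mathbb C^m$, by $\mathbb P$ the projective space $\mathbb{CP}^{m-1}$, and by $\langle\cdot,\cdot\rangle$ the *real* inner product of $\mathbb C^m$.

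### 3.1 Cayley functions

**Definition 3.1.** A *Cayley function* on a manifold $X$ is a smooth function $u:X\times\mathbb S\to\mathbb R$ such that
$$u(p,e^{i\theta}w)=\cos\theta\;u(p,w)+\sin\theta\;u(p,iw).$$
Its *hypersurface* is $Z(u)=\{(p,[w])\in X\times\mathbb P: u(p,w)=u(p,iw)=0\}$. The function $u$ is *regular* if $du\neq0$ at every $(p,w)$ lying over $Z(u)$.

A Cayley function is the same thing as a section over $X\times\mathbb P$ of the real dual $L$ of the tautological line bundle. It is regular exactly when this section is transverse to zero. In that case $Z(u)$ is a submanifold of real codimension two.

A smooth map $z:X\to\mathbb C^m$ defines the Cayley function
$$u_z(p,w)=\langle z(p),w\rangle .$$
Any smooth function $\varphi$ on $X\times\mathbb S$ defines the Cayley function
$$\mathcal F\varphi(p,w)=\frac1\pi\int_0^{2\pi}\cos\theta\;\varphi(p,e^{i\theta}w)\,d\theta .$$
The operator $\mathcal F$ fixes the functions that are linear in $w$. It multiplies uniform bounds on a function, or on its derivatives in $p$ or $w$, by at most $2$.

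### 3.2 Sufficient conditions for a zero set to be diffeomorphic to $N$

**Theorem 3.2.** *Let $n\ge5$ and $X=N\times\mathbb D$. Let $z_t:X\to\mathbb C^m$, $t\in I$, be a smooth family of maps without zeros on $\partial X$. Assume that:*

1. *$z_1$ is the projection onto $\mathbb D$;*
2. *$z_0$ is transverse to $0$, and the projection $z_0^{-1}(0)\to N$ is a homotopy equivalence;*
3. *there is a smooth family of regular Cayley functions $u_t$ such that $u_t=u_{z_t}$ near $\partial X$ for all $t$, and on all of $X$ for $t=0,1$.*

*Then the projection $z_0^{-1}(0)\to N$ is homotopic to a diffeomorphism.*

The intermediate maps $z_t$ may have singular zero sets. Only two real equations at a time have to be transverse, which is what makes estimates independent of $n$ possible. The proof is given in Appendix A.

## 4 Equivalence between the smooth structures of close manifolds

Our main result is as follows.

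**Theorem 4.1.** *There is a constant $\varepsilon>0$ such that, for every $n$ and all closed connected Riemannian $n$-manifolds $M$ and $N$:*

1. *every homeomorphism $M\to N$ of distortion at most $1+\varepsilon$ is homotopic to a diffeomorphism;*
2. *if $M$ and $N$ have $|\sec|\le1$ and injectivity radius at least $1$, and $d_{GH}(M,N)<\varepsilon$, then they are diffeomorphic.*

Both statements are deduced in Section 7 from one that concerns a single scale.

**Theorem 4.2.** *There is an absolute constant $\delta_0>0$ such that, if $n\ge5$ and $M$ and $N$ are $\delta_0$-close, then $f$ is homotopic to a diffeomorphism.*

The proof has two parts. In Section 5 we deform the family (1), after stabilization, to a linear one. In Section 6 we follow this deformation by regular Cayley functions and apply Theorem 3.2.

## 5 Stable linearization of near-isometries

**Theorem 5.1.** *Let $h:E\to F$ be a continuous fibrewise $\delta$-near-isometry between Euclidean vector bundles over a closed manifold $B$. There is a Euclidean bundle $G$ such that $h\oplus\mathrm{id}_G$ is homotopic, through fibrewise $O(\delta)$-near-isometries, to a linear isometry.*

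We shall average $h$ along a random walk. The averaged map nearly preserves inner products for most pairs of directions used by the walk. A fixed point argument selects walks for which this holds for all pairs. These walks need not depend continuously on the point of $B$, and the transfer takes care of this.

### 5.1 Averaging along a random walk

Let $h:V\to V'$ be a $\delta$-near-isometry. Let $\mu$ be a finitely supported probability measure on pairs of unit vectors of $V$, let $s\in I$, and let $k\ge2$. We define a random vector $\xi$ as follows. With probability $1-s$ it is $0$. Otherwise we draw $(x,y)$ from $\mu$ and choose $\xi$ uniformly among $x,-x,y,-y$. With independent copies $\xi_1,\dots,\xi_k$ of $\xi$, put
$$\bar h(x)=\mathbb E\,h(x+\xi_2+\dots+\xi_k),\qquad e(x,y)=\langle\bar h(x),\bar h(y)\rangle-\langle x,y\rangle .$$
The map $\bar h$ is odd. Thus $e$ is symmetric and odd in each variable.

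**Lemma 5.2.** *We have $\int|e|\,d\mu\le7\delta$.*

*Proof.* If $s=0$, then $\bar h=h$ and there is nothing to prove. Let $s>0$ and $\Sigma=\xi_1+\dots+\xi_k$. Then $\mathbb E|\Sigma|^2=ks$ and $\mathbb E\,h(\Sigma)=0$. Hoeffding's orthogonal decomposition [8] reads
$$h(\Sigma)=\sum_i\bar h(\xi_i)+R,$$
where $R$ is the sum of the components of order at least two. In particular $\mathbb E[R\mid\xi_i]=0$.

Let $(\xi,\xi')$ be any coupling of two copies of $\xi$. Take $k$ independent copies of this pair, and define $\Sigma'$ and $R'$ from the second entries. Both $R$ and $R'$ have mean zero conditionally on any one pair. Therefore
$$\mathbb E\langle h(\Sigma),h(\Sigma')\rangle=k\,\mathbb E\langle\bar h(\xi),\bar h(\xi')\rangle+\mathbb E\langle R,R'\rangle .$$
The left side differs from $\mathbb E\langle\Sigma,\Sigma'\rangle=k\,\mathbb E\langle\xi,\xi'\rangle$ by at most $\delta\,\mathbb E(|\Sigma||\Sigma'|)\le\delta ks$. Hence
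$$\big|k\,\mathbb E\,e(\xi,\xi')+\mathbb E\langle R,R'\rangle\big|\le\delta ks.\tag{3}$$

We apply (3) to three couplings. First, $\xi'=\xi$ gives
$$k\,\mathbb E\,e(\xi,\xi)+\mathbb E|R|^2\le\delta ks .$$
Second, let $\xi'$ be equal to $\xi$ with probability $1/2$, and an independent copy otherwise. A component of order $j$ then contributes $2^{-j}$ times its squared norm to $\mathbb E\langle R,R'\rangle$, so
$$\tfrac12k\,\mathbb E\,e(\xi,\xi)+\tfrac14\mathbb E|R|^2\ge-\delta ks .$$
These two inequalities give $\mathbb E|R|^2\le6\delta ks$. By (3) and Cauchy–Schwarz, $|\mathbb E\,e(\xi,\xi')|\le7\delta s$ for every coupling.

For the third coupling, set $\xi=\xi'=0$ with probability $1-s$. Otherwise draw $(x,y)$ from $\mu$, and let $\sigma=\pm1$ satisfy $\sigma e(x,y)=|e(x,y)|$. Then choose $(\xi,\xi')$ uniformly among $\pm(x,\sigma y)$ and $\pm(\sigma y,x)$. Both marginals have the law of $\xi$, and $\mathbb E\,e(\xi,\xi')=s\int|e|\,d\mu$. ∎

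### 5.2 Choosing the walk

We return to Theorem 5.1. After adding a complement of $E$ to both bundles, we may assume that $E=B\times\mathbb R^d$. We approximate $h$ on the unit sphere bundle by a smooth odd map and extend it homogeneously. After doubling $\delta$, we may thus assume that $h$ is smooth off the zero section. The maps $h_b$ then have a common Lipschitz constant, which is also a Lipschitz constant for all their averages.

Choose a finite set $\Pi$ of pairs of unit vectors so dense that, for any of these averages, $|e|\le7\delta$ on $\Pi$ implies $|e|<8\delta$ on all pairs of unit vectors. Let $\Delta\subset\mathbb R^q$, $q=|\Pi|$, be the simplex of probability measures on $\Pi$. For $(b,s,\mu)\in B\times I\times\Delta$, restrict the average of $h_b$ to the unit sphere, and let $\hat h_{b,s,\mu}$ be its homogeneous extension. This map depends continuously on $(b,s,\mu)$, and $\hat h_{b,0,\mu}=h_b$.

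**Lemma 5.3.** *If $k$ is large enough, there is a continuous family of linear maps $A_{b,\mu}$ with $|\hat h_{b,1,\mu}-A_{b,\mu}|\le\delta$ on the unit sphere.*

*Proof.* Let $T=\xi_2+\dots+\xi_k$ and $A_{b,\mu}=\mathbb E\,dh_b(T)$, with the convention $dh_b(0)=0$. For a unit vector $x$,
$$\hat h_{b,1,\mu}(x)-A_{b,\mu}x=\mathbb E\big[h_b(T+x)-h_b(T)-dh_b(T)x\big].$$
The expression in brackets is bounded, and by homogeneity it tends to $0$ uniformly as $|T|\to\infty$. By Kleitman's theorem [13], a sum of $k-1$ unit vectors with independent random signs lies in a given open unit ball with probability $O(k^{-1/2})$. So the probability that $T$ lies in a fixed bounded set tends to $0$, uniformly in $\mu$. ∎

We fix such a $k$. Both $k$ and $\Pi$ depend on $h$ and $d$, but neither affects the constant in Lemma 5.2. Define the open set
$$\Omega=\{(b,s,\mu): |e|<8\delta\text{ on all pairs of unit vectors}\}.$$
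As in Nash's proof of the existence of equilibria [18], define $\Theta:B\times I\times\Delta\to\Delta$ by
$$\Theta(b,s,\mu)=\frac{\mu+\gamma}{1+\|\gamma\|_1},\qquad\gamma(x,y)=\max\big(|e(x,y)|-7\delta,\,0\big)\quad\text{for }(x,y)\in\Pi .$$

**Lemma 5.4.** *If $\Theta(b,s,\mu)=\mu$, then $(b,s,\mu)\in\Omega$.*

*Proof.* At a fixed point, $\gamma=\|\gamma\|_1\,\mu$. If $\gamma\ne0$, then $|e|>7\delta$ on the support of $\mu$, contrary to Lemma 5.2. So $|e|\le7\delta$ on $\Pi$. ∎

The next lemma is the parametrized form of Brouwer's theorem due to Dold [5]. We include the construction. Let $\varpi:\Omega\to B\times I$ be the projection.

**Lemma 5.5.** *For every generalized cohomology theory $\mathcal E$, there is a homomorphism $\tau:\mathcal E^0(\Omega)\to\mathcal E^0(B\times I)$ with $\tau\varpi^*=\mathrm{id}$. It is compatible with restriction to $s=0$ and to $s=1$.*

*Proof.* Let $r:\mathbb R^q\to\Delta$ be a retraction and put $\zeta(b,s,v)=v-\Theta(b,s,r(v))$. The map $\zeta$ is proper, and it vanishes only at fixed points. So there is $\eta>0$ such that $|\zeta|\le\eta$ implies $(b,s,r(v))\in\Omega$. Collapsing the complement of the open $\eta$-ball in the last factor, we obtain a map over $B\times I$,
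$$(B\times I)_+\wedge S^q\to\Omega_+\wedge S^q,\qquad(b,s,v)\mapsto\big((b,s,r(v)),\ \zeta(b,s,v)\big).$$
The homotopy $v-\lambda\Theta$, $\lambda\in I$, shows that its composite with $\varpi$ is homotopic to the identity over $B\times I$. Let $\tau$ be the induced homomorphism. ∎

### 5.3 The space of near-isometries

We use the following theorem of Boardman and Vogt [1]; see May [16] and [17, Chapter I, §1].

**Theorem 5.6 (Boardman–Vogt).** *Let $Q$ be a continuous functor from Euclidean spaces and isometric isomorphisms to based spaces. Suppose that it has a natural, associative, commutative and unital sum $Q(V)\times Q(V')\to Q(V\oplus V')$, and that the resulting maps $Q(V)\to Q(V\oplus V')$ are closed embeddings. Then the path component $Q^0$ of the base point in $\bigcup_dQ(\mathbb R^d)$ is weakly equivalent to an infinite loop space.*

Let $C$ be a large absolute constant, with $C\delta<1$. Let $Q(V)$ be the space of $C\delta$-near-isometries of $V$, with the compact-open topology, modulo composition on the left with $O(V)$. This action is free because near-isometries are surjective. The base point is the class of the linear isometries. Isometric isomorphisms act by conjugation, and the sum is the direct sum. Theorem 5.6 applies, since direct sums do not increase the constant $C\delta$. Hence there is a cohomology theory $\mathcal E$ with $\mathcal E^0(\,\cdot\,)=[\,\cdot\,,Q^0]$ on spaces of CW homotopy type.

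The families $h$ and $\hat h$ define maps $c:B\to Q(\mathbb R^d)$ and $\hat c:\Omega\to Q(\mathbb R^d)$ with two properties.

- Over $s=0$, we have $\hat c=c\circ\varpi$.
- Over $s=1$, the map $\hat c$ is homotopic to the base point. Indeed, Lemma 5.3 gives $\|A^*A-\mathrm{id}\|=O(\delta)$ there. So the straight paths from $\hat h$ to $A$, and from $A$ to the isometry $A(A^*A)^{-1/2}$, consist of $C\delta$-near-isometries.

**Conclusion.** The set $\Omega'=\hat c^{-1}(Q^0)$ is open and closed in $\Omega$, and it contains the part of $\Omega$ over $s=1$. Apply Lemma 5.5 in ordinary cohomology to its indicator function. We get a locally constant function on $B\times I$. It equals $1$ at $s=1$, and it equals the indicator function of $c^{-1}(Q^0)$ at $s=0$. Hence $c$ maps into $Q^0$, and $\Omega'$ also contains the part of $\Omega$ over $s=0$.

Redefine $\hat c$ to be the base point outside $\Omega'$. The class $\tau[\hat c]\in\mathcal E^0(B\times I)$ restricts to $[c]$ at $s=0$ and to $0$ at $s=1$. Thus $c$ is homotopic to the base point. By compactness the homotopy takes place in some $Q(\mathbb R^{d+j})$.

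A free action of a compact Lie group on a metrizable space has local sections. Therefore the $C\delta$-near-isometries $\mathbb R^{d+j}\to F_b\oplus\mathbb R^j$, $b\in B$, form a fibre bundle over $B\times Q(\mathbb R^{d+j})$. We lift the homotopy, starting from $h\oplus\mathrm{id}$. The lift ends in a family of linear isometries. This proves Theorem 5.1. ∎

## 6 Isotopy of the Cayley hypersurfaces

We regularize a real function by taking a smooth maximum of local models, in the manner of Richberg [21]. The proof of the following lemma is in Appendix B.

**Lemma 6.1.** *Let $A$ be a compact subset of a Riemannian manifold, and let $\varphi$ be a function on its $\rho$-neighborhood. Suppose that for each $p\in A$ there is a smooth function $\ell_p$ on $B(p,\rho)$ with $|\ell_p-\varphi|\le\eta$. Then there is a smooth function $\bar\varphi$ near $A$ such that, at each $q\in A$, we have $|\bar\varphi-\varphi|\le3\eta$, and $d\bar\varphi$ is within $40\eta/\rho$ of the convex hull of the covectors $d\ell_p(q)$ with $d(p,q)<\rho$.*

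We always apply it with $\rho=\sqrt\delta$ and $\eta=O(\delta)$.

### 6.1 The Euclidean setting

Let $h:V\to\mathbb C^m$ be a near-isometry. A Cayley function $u(a,w)$ on the unit ball of $V$ is *admissible for $h$* if:

- **(A1)** the function $u(a,w)-\langle h(a),w\rangle$ and its gradient in $w$ have norm less than $1/100$;
- **(A2)** $|\partial_bu(a,w)-\langle h(b),w\rangle|<1/100$ for every unit vector $b\in V$, where $\partial_b$ is the derivative in $a$ in the direction $b$.

These conditions are convex in $u$ and open in $h$. An admissible function has no critical point: choose $b$ in (A2) so that $h(b)$ is a positive multiple of $w$.

**Lemma 6.2.** *Every $O(\delta)$-near-isometry $h:V\to\mathbb C^m$ has an admissible function.*

*Proof.* Let $\varphi(a,w)=\langle h(a),w\rangle$ on $V\times\mathbb S$. Given $(a_0,w_0)$ with $|a_0|\le1$, choose $c$ with $h(c)=w_0$ and put
$$\ell(a,w)=\langle a-a_0,c\rangle+\langle h(a_0),w\rangle .$$
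Within distance $\sqrt\delta$ of $(a_0,w_0)$ we have $|h(a)-h(a_0)|=O(\sqrt\delta)$, and so
$$\varphi-\ell=\langle h(a)-h(a_0),\,w-w_0\rangle+O(\delta)=O(\delta).$$
On the same ball, the gradient in $w$ of $\varphi-\ell$ is $O(\sqrt\delta)$, and $\partial_b\ell=\langle b,c\rangle=\langle h(b),w\rangle+O(\sqrt\delta)$. Lemma 6.1 gives a function $\bar\varphi$ for which the errors in (A1) and (A2) are $O(\sqrt\delta)$. The same holds for $u=\mathcal F\bar\varphi$. ∎

### 6.2 The Riemannian setting

Let $M$ and $N$ be $\delta$-close. Give $TN$ the Sasaki metric, and consider
$$A=\{(x,y,r)\in M\times TN: d(x,g(y))\le1,\ |r|\le1\},\qquad\varphi(x,y,r)=\langle\log_yf(x),r\rangle .$$
The derivatives of $\varphi$ along $TN$ are controlled, but those along $M$ involve $df$ and are not. The next lemma controls both at once.

**Lemma 6.3.** *There is a smooth function $\bar\varphi$ near $A$ such that, on $A$:*

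1. *$\bar\varphi-\varphi$ and its gradient along $TN$ are $O(\sqrt\delta)$;*
2. *in the coordinate $a=\log_{g(y)}x$, we have $\partial_b\bar\varphi=\langle h_y(b),r\rangle+O(\sqrt\delta)|b|$ for all $b\in T_{g(y)}M$.*

*Proof.* Fix $(x_0,y_0,r_0)\in A$, and put
$$\zeta=\log_{y_0}f(x_0),\qquad c=\log_{x_0}g\big(\exp_{y_0}(\zeta+r_0)\big).$$
The map $\log_{x_0}x\mapsto\log_{y_0}f(x)-\zeta$ fixes $0$, changes distances by $O(\delta)$ on the ball of radius $4$, and sends $c$ to $r_0+O(\delta)$. Hence
$$\langle\log_{x_0}x,c\rangle=\langle\log_{y_0}f(x)-\zeta,\,r_0\rangle+O(\delta)\qquad\text{for }d(x,x_0)\le4 .$$
Writing $P=P_{y_0y}$, we take as local model
$$\ell(x,y,r)=\langle\log_{x_0}x,c\rangle-\langle\log_{y_0}y,r_0\rangle+\langle\zeta,Pr\rangle .$$

Let $(y,r)$ be within $\sqrt\delta$ of $(y_0,r_0)$, and let $d(x,x_0)\le4$. By Lemma 2.1,
$$|Pr-r_0|=O(\sqrt\delta),\qquad P\log_yf(x)=\log_{y_0}f(x)-\log_{y_0}y+O(\delta).$$
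It follows that
$$\varphi-\ell=\big\langle\log_{y_0}f(x)-\zeta-\log_{y_0}y,\ Pr-r_0\big\rangle+O(\delta).\tag{4}$$
This is $O(\sqrt\delta)$, and it is $O(\delta)$ when $d(x,x_0)\le\sqrt\delta$. So Lemma 6.1 applies. It remains to check the two derivative estimates for $\ell$ on the ball of radius $\sqrt\delta$.

The vertical gradients of $\varphi$ and $\ell$ along $TN$ are $\log_yf(x)$ and $P^{-1}\zeta$. By Lemma 2.1, the horizontal gradients are $-r+O(\delta)$ and $-P^{-1}r_0+O(\delta)$. Both differences are $O(\sqrt\delta)$, which gives the first estimate.

For the second, fix $(y,r)$ and view $\ell$ as a function of $a$ on the whole unit ball, where $d(x,x_0)\le3$. It is $O(\delta)$-close in $C^1$ to an affine function, by Lemma 2.1. It is uniformly $O(\sqrt\delta)$-close to $\langle h_y(a),r\rangle$, by (4) and (2). Thus, for a unit vector $b$,
$$\partial_b\ell=\ell(b)-\ell(0)+O(\delta)=\langle h_y(b),r\rangle+O(\sqrt\delta).$$
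The general case follows by homogeneity. ∎

### 6.3 Building the isotopy

We now prove Theorem 4.2.

**The manifold $X$.** Apply Theorem 5.1 to the map (1), and let $G$ be the resulting bundle. Choose a Hermitian bundle $G'$ containing $G\otimes\mathbb C$, together with a unitary trivialization
$$(TN\otimes\mathbb C)\oplus G'=N\times\mathbb C^m,\qquad m\ge3 .$$
Let $\nu$ be the real orthogonal complement of $TN$ in this bundle. At a point $y$, we write $w=w^T+w^\nu$ accordingly. Let $\nabla$ be the sum of the complexified Levi-Civita connection and any unitary connection on $G'$. It preserves the metric, the multiplication by $i$, and the splitting $TN\oplus\nu$. No bound on the trivialization will be needed.

Put $V=g^*TM\oplus\nu$. Since $G\subset\nu$, we have fibrewise $O(\delta)$-near-isometries $h_t:V\to N\times\mathbb C^m$ with $h_0=h\oplus\mathrm{id}_\nu$ and $h_1$ a linear isometry. By approximation we may take $h_1$ smooth. Let $X$ be the unit disc bundle of $V$, identified with $N\times\mathbb D$ by $h_1$. A point of $X$ is a triple $(y,a,v)$. Setting $x=\exp_{g(y)}a$ embeds $X$ in $M\times\nu$ with codimension zero.

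**The maps $z_t$.** Define
$$z_0=\log_yf(x)+v=k_y(a)+v\in\mathbb C^m .$$
Its zero set is the graph $\{y=f(x),\,v=0\}$, all of which lies in $X$. The derivative in $(y,v)$ is invertible there. So $z_0$ is transverse to $0$, its zero set is diffeomorphic to $M$, and the projection of this set to $N$ is $f$. By (2), we can choose a smooth family $z_t$ from $z_0$ to $z_1=h_1$ with $|z_t-h_t|\le1/100$ on $X$.

**From $u_{z_0}$ to an admissible function.** With $\bar\varphi$ as in Lemma 6.3, put
$$\omega=\mathcal F\big[(\bar\varphi-\varphi)(x,y,w^T)\big].$$
For $-1\le t\le0$, set $z_t=z_0$ and $u_t=u_{z_0}+(1+t)\omega$.

These functions have no critical point. To see this, fix $x$ and move $y$ with velocity $-w^T$. Keep $w$ parallel for $\nabla$, and let $v$ have covariant derivative $w^\nu$. By Lemma 2.1, $u_{z_0}$ changes at the rate
$$|w^T|^2+|w^\nu|^2+O(\delta)=1+O(\delta).$$
Each vector $(e^{i\theta}w)^T$ is parallel along this motion. So $\omega$ changes at the rate $O(\sqrt\delta)$, by Lemma 6.3(1).

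The function reached at $t=0$ is
$$u_0=u_{z_0}+\omega=\mathcal F\big[\bar\varphi(x,y,w^T)\big]+\langle v,w\rangle .$$
It is admissible for $h_0$ on every fibre of $X\to N$. Condition (A1) follows from the first expression, (2) and Lemma 6.3(1). Condition (A2) follows from the second expression and Lemma 6.3(2).

**From there to $u_{z_1}$.** The function $u_1=u_{z_1}$ is admissible for the linear map $h_1$. Lemma 6.2 gives an admissible function for every $(y,t)\in N\times I$. In a local isometric trivialization of $V$, this function remains admissible for nearby parameters. By convexity, a partition of unity on $N\times I$ yields a smooth family $u_t$, $t\in I$, that joins $u_0$ to $u_1$ and is admissible for $h_t$ on every fibre. These functions have no critical point either.

**Conclusion.** Let $\chi:X\to I$ be a smooth function equal to $1$ where $|(a,v)|\le1/2$ and to $0$ near $\partial X$. For $-1\le t\le1$, put
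$$\tilde u_t=u_{z_t}+\chi\,(u_t-u_{z_t}).$$
Where $|(a,v)|<1/2$, we have $\tilde u_t=u_t$, which has no critical point. Elsewhere $|z_t|\ge2/5$, while $\tilde u_t-u_{z_t}$ and its gradient in $w$ have norm at most $1/50$. At a zero of $\tilde u_t$ in this region, $|\langle z_t,w\rangle|\le1/50$. The gradient in $w$ of $u_{z_t}$ is $z_t-\langle z_t,w\rangle w$, and its norm is then at least $2/5-1/50>1/50$. So every $\tilde u_t$ is regular.

After reparametrizing $[-1,1]$ to make the families smooth at $t=0$, the assumptions of Theorem 3.2 hold. Hence $f$ is homotopic to a diffeomorphism. Every smallness condition imposed on $\delta$ was absolute, so Theorem 4.2 is proved. ∎

## 7 Passage to the Lipschitz and Gromov–Hausdorff distances

We now prove Theorem 4.1. For the finitely many dimensions $n\le4$, it follows from the theorems of Shikata [22] and Gromov [7, 2] recalled in the introduction. Shikata's diffeomorphism approximates the given map and is therefore homotopic to it. Assume from now on that $n\ge5$.

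**Bi-Lipschitz homeomorphisms.** Let $f_0$ have distortion at most $1+\varepsilon$, with $\varepsilon\le\delta_0/40$. Rescale $N$ so that $\operatorname{Lip}(f_0^{-1})=1$. Then multiply both metrics by a large constant, so that $|\sec|\le\delta_0$ and the injectivity radii exceed $100$. The maps $f_0$ and $f_0^{-1}$ change distances up to $20$ by at most $\delta_0/2$. Sufficiently close smooth approximations $f$ and $g$ of these maps make $M$ and $N$ $\delta_0$-close. Since $f$ is homotopic to $f_0$, Theorem 4.2 gives the first statement.

**Gromov–Hausdorff approximations.** Multiply all distances by $\lambda=\max(101,\delta_0^{-1/2})$. There is then a correspondence between $M$ and $N$ that changes distances by at most $\eta=2\lambda\varepsilon$. Choose a finite $\eta$-dense set $\{x_i\}\subset M$, corresponding points $y_i\in N$, and a smooth partition of unity subordinate to the balls $B(x_i,2\eta)$. Let $f(x)$ be the Riemannian center of mass of the $y_i$ with these weights [12]. This is a smooth map.

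If $y$ corresponds to $x$, all the $y_i$ of nonzero weight lie in the convex ball of radius $3\eta$ around $y$, and so does $f(x)$. Define $g$ in the same way. Then $f$ and $g$ change distances by at most $7\eta$, and their composites move points by at most $7\eta$. Theorem 4.2 applies when $14\lambda\varepsilon\le\delta_0$. This proves the second statement. ∎

**Remark 7.1.** A constant is the correct order for Shikata's threshold. An exotic sphere $\Sigma^7$ is bi-Lipschitz homeomorphic to $S^7$. Hence $\Sigma^7\times T^j$ and $S^7\times T^j$ are related by a homeomorphism whose distortion does not depend on $j$. They are not diffeomorphic: since $\operatorname{Wh}(\mathbb Z^i)=0$, the circle factors could otherwise be cancelled one at a time by the $s$-cobordism theorem.

**Remark 7.2.** We have not computed a numerical value of $\varepsilon$. Also, the diffeomorphism comes from the $s$-cobordism theorem, so we obtain no bound on its distortion or on its distance to $f$.

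## Overview of the appendices

- **A.** We show that a zero set and its Cayley hypersurface have the same surgery obstruction, and deduce Theorem 3.2.
- **B.** We prove the gluing lemma used in Section 6.

## A Surgery on Cayley hypersurfaces (Proof of Theorem 3.2)

### A.1 Surgery obstructions

Let $\Lambda=\mathbb Z[\pi_1N]$, with the involution twisted by the orientation character. The manifolds below map to $N$, and chains and stable maps are taken equivariantly on the induced covers. We write $C[i]$ for the complex $C$ with degrees raised by $i$. We use the following results of Wall [23, §§3–6] and Ranicki [20].

**(S1)** Let $\psi:A\to A'$ be a degree one normal map of compact $j$-manifolds. The dual of the induced map of Thom spaces is a stable map $F_\psi:A'/\partial A'\to A/\partial A$, which splits $\psi_*$ on relative chains. The complementary summand is the *kernel* $K(\psi)$. The quadratic construction on $F_\psi$, evaluated on $[A']$, gives the kernel a quadratic structure. If $\psi$ is a simple homotopy equivalence on the boundary, the class of the kernel is Wall's obstruction $\sigma(\psi)\in L^s_j(\Lambda)$.

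**(S2)** The quadratic construction is natural for maps of spaces that intertwine two stable maps. For $F\wedge\mathrm{id}_T$, it is the tensor product of the quadratic construction on $F$ and the symmetric construction on $T$.

**(S3)** The obstruction is invariant under normal cobordism relative to the boundary. For $j\ge6$ and $\pi_1A'=\pi_1N$, it vanishes exactly when $\psi$ is so cobordant to a simple homotopy equivalence. Tensoring with the form $(1)$ on $\mathbb Z[2i]$ is an isomorphism $L^s_j(\Lambda)\to L^s_{j+4i}(\Lambda)$.

### A.2 Two normal maps

Put $B=N\times I$ and $Y=X\times I$. View the families $z_t$ and $u_t$ as a map $z$ and a Cayley function $u$ on $Y$. We may assume that they are constant in $t$ near $t=0,1$. We multiply both by a positive function on $Y$, equal to $1$ at $t=1$, so that $|z|<1$ off $\partial X\times I$ and $|z_t|=|z_1|$ near $\partial X$. We then perturb $z$ away from $\partial Y$ to make it transverse to $0$. Each $u_t$ is still regular, and $u=u_z$ near $\partial Y$.

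Let $W=z^{-1}(0)$ and let $\psi:W\to B$ be the projection. The normal bundle of $W$ is framed by $dz$, so $\psi$ is a degree one normal map. It is the identity at $t=1$. At $t=0$ it is the homotopy equivalence $\psi_0:z_0^{-1}(0)\to N$.

The map $\alpha=(\mathrm{pr}_B,z):Y\to B\times\mathbb D$ is homotopic to the identity through maps respecting the faces, since $z_t$ is homotopic to $z_1$. For a small ball $\mathbb D'$ around $0$, we have $z^{-1}(\mathbb D')=W\times\mathbb D'$, with $z$ the second projection. After a homotopy of its first component, we may assume that $\alpha=\psi\times\mathrm{id}$ on $W\times\mathbb D'$.

The model hypersurface is
$$H=\{(\zeta,[w])\in\mathbb D\times\mathbb P:\zeta\perp\mathbb Cw\}.$$
It is the disc bundle of the orthogonal complement of the tautological line bundle over $\mathbb P$. It has dimension $4m-4$, and the Euler number of this bundle is $1$. Let $H'\cong H$ be the part lying over $\mathbb D'$.

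The hypersurface $Z=Z(u_z)$ is the transverse preimage of $B\times H$ under $\alpha\times\mathrm{id}_{\mathbb P}$. We obtain a degree one normal map
$$\Psi:Z\to B\times H,$$
whose bundle data come from $TZ\oplus L\cong TY\oplus T\mathbb P$. Over $B\times H'$ it is the product normal map $\psi\times\mathrm{id}_{H'}$.

### A.3 Comparison of the kernels

Collapsing onto $W\times H'$ and evaluating the Thom class of $H'$ defines a chain map
$$\kappa:C(Z,\partial Z)\to C(W,\partial W)\otimes C(H',\partial H')\to C(W,\partial W)[2m-2].$$
There is a corresponding map for $B\times H$. The collapse maps intertwine $\Psi$ and $\psi\times\mathrm{id}$. They are dual to inclusions of Thom spaces, so they also intertwine $F_\Psi$ and $F_\psi\wedge\mathrm{id}$. Thus $\kappa$ induces a map of kernels.

**Lemma A.1.** *The map $K(\Psi)\to K(\psi)[2m-2]$ is a simple chain equivalence. The same holds for the restrictions $\Psi_0$ and $\psi_0$ to $t=0$.*

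*Proof.* Let $c$ be a cocycle generating $H^2(\mathbb P)$, and let $p:Z\to Y$ be the projection. The maps $p_*(\,\cdot\cap c^j)$ and $\kappa$ define
$$\Gamma:C(Z,\partial Z)\longrightarrow\bigoplus_{j=0}^{m-2}C(Y,\partial Y)[2j]\ \oplus\ C(W,\partial W)[2m-2].$$
We claim that $\Gamma$ is a simple equivalence. Let $Y'$ be the closure of $Y\setminus(W\times\mathbb D')$. Over $Y'$, the map $p$ is a bundle whose fibres are hyperplanes $\mathbb{CP}^{m-2}\subset\mathbb P$, and $\kappa$ vanishes. By the Leray–Hirsch theorem, $\Gamma$ is an equivalence on the subcomplexes lying over $Y'$.

On the quotient complexes, $\Gamma$ is the tensor product of $C(W,\partial W)$ with
$$C(H,\partial H)\longrightarrow\bigoplus_{j=0}^{m-2}C(\mathbb D,\mathbb S)[2j]\ \oplus\ \mathbb Z[2m-2].\tag{5}$$
Both sides of (5) have homology $\mathbb Z$ in the degrees $2m-2+2i$ for $0\le i\le m-1$, and no other homology. The generator on the left is the part of $H$ over $\mathbb{CP}^i$. For $i=0$, the Thom class takes the value $1$ on it. For $i\ge1$, its cap product with $c^{i-1}$ is the part of $H$ over $\mathbb{CP}^1$. This part projects onto $\mathbb D$ with degree $\pm1$, because a generic vector is orthogonal to exactly one complex line of $\mathbb C^2$. So (5) is an equivalence.

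Now filter by the skeleta of $Y'$ and of $W$. The graded pieces of $\Gamma$ are induced from equivalences of finite complexes over $\mathbb Z$, and so have zero torsion. This proves the claim.

The same argument applies to $B\times H$. Under the two equivalences, $\Psi_*$ becomes the direct sum of $\psi_*[2m-2]$ and of shifted copies of $\alpha_*$. Since $\alpha_*$ is a simple equivalence, the lemma follows. The proof at $t=0$ is identical. ∎

**Lemma A.2.** *If $\psi$ and $\Psi$ are simple homotopy equivalences on the boundaries, then $\sigma(\Psi)$ is the image of $\sigma(\psi)$ under the isomorphism $L^s_{n+1}(\Lambda)\to L^s_{n+1+4(m-1)}(\Lambda)$.*

*Proof.* By (S2), the collapse carries the quadratic structure of $K(\Psi)$ to the product of that of $K(\psi)$ with the symmetric structure on $C(H',\partial H')$. The Thom class $U$ carries this symmetric structure to the form on $\mathbb Z[2m-2]$ given by $\langle U\cup U,[H']\rangle$. This number is the Euler number, which is $1$. By Lemma A.1, $\kappa$ is therefore a simple equivalence of quadratic complexes from $K(\Psi)$ to $K(\psi)\otimes(\mathbb Z[2m-2],1)$. ∎

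### A.4 Vanishing of the obstruction

The sections $u_z$ and $u$ of $L$ are transverse to zero and agree near $\partial Y$. A generic homotopy between them, constant near $\partial Y$, has as zero set a cobordism $T$ from $Z$ to $Z(u)$ relative to the boundary. It maps to $B\times\mathbb P$, and its stable tangent bundle is the restriction of $TY\oplus T\mathbb P-L$. Since $B\times H\to B\times\mathbb P$ is a disc bundle, the lift given by $\Psi$ on $Z$ and on the side of $T$ extends over $T$. Thus $\Psi$ is normally cobordant, relative to the boundary, to a map
$$\Psi':Z(u)\to B\times H .$$

Every $u_t$ is regular, so $t:Z(u)\to I$ is a submersion. It is also a submersion on the side boundary, which is a bundle over $\partial X\times I$. Ehresmann's theorem gives
$$Z(u)\cong Z(u_1)\times I=N\times H\times I .$$
Under this identification, the $N\times H$ component of $\Psi'$ is a homotopy of maps of pairs, from $\Psi_0$ to the identity. So $\Psi'$ is homotopic to a diffeomorphism through maps respecting the faces. It is therefore a simple homotopy equivalence, as is its restriction to every face. In particular $\Psi_0$ is a simple equivalence of pairs, and $\sigma(\Psi)=\sigma(\Psi')=0$.

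By Lemma A.1, the homotopy equivalence $\psi_0$ is simple. By Lemma A.2, $\sigma(\psi)=0$. Since $n+1\ge6$, surgery on the interior of $W$ produces a simple homotopy equivalence onto $N\times I$. Its source is an $s$-cobordism between $z_0^{-1}(0)$ and $N$, hence a product. The resulting diffeomorphism $z_0^{-1}(0)\to N$ is homotopic to $\psi_0$. ∎

## B Gluing local models (Proof of Lemma 6.1)

Choose points $p_1,\dots,p_J$ that are $\rho/100$-dense in $A$. By [6], there are smooth functions $b_j$ with $|db_j|\le2$ and $|b_j-d(p_j,\cdot)|\le\rho/100$. On $B(p_j,\rho)$, put
$$v_j=\ell_{p_j}-20\,\eta\,b_j/\rho .$$
At a point $q$ within $\rho/100$ of $A$, the following bounds hold:

- $v_j\le\varphi+1.2\,\eta$ whenever $v_j$ is defined;
- $v_j\ge\varphi-1.6\,\eta$ for the nearest point $p_j$;
- $v_j\le\varphi-8.8\,\eta$ whenever $\rho/2\le d(p_j,q)<\rho$.

Define the *smooth maximum* of finitely many numbers $s_j$ as $\mathbb E\max_j(s_j+\beta_j)$, where the $\beta_j$ are independent and have a common smooth density supported in $[-\eta,\eta]$. It is a smooth function within $\eta$ of the maximum. Its partial derivatives are nonnegative and sum to $1$. A variable lying more than $2\eta$ below the maximum can be dropped without changing its value.

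Let $\bar\varphi(q)$ be the smooth maximum of those $v_j(q)$ that are defined. By the last two bounds, each $v_j$ can be dropped near the boundary of its domain, so $\bar\varphi$ is smooth near $A$. By the first two bounds, $|\bar\varphi-\varphi|\le3\eta$. Finally, $d\bar\varphi$ is a convex combination of the $dv_j$, and $|dv_j-d\ell_{p_j}|\le40\eta/\rho$. ∎
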